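# Greatest common divisors on semiabelian varieties and Vojta's conjecture for blow-ups of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a closed subscheme of codimension at least two in a semiabelian variety over a number field. We prove that, on a subgroup of finite rank, the logarithmic gcd attached to $Y$ is at most $\varepsilon$ times the height plus a constant, outside finitely many proper cosets. This gives Vojta's main conjecture for all varieties birational to abelian varieties. It also gives the elliptic and mixed gcd bounds that Silverman deduced from Vojta's conjecture in 2005.

## 1. Introduction

### The problem and earlier work

For a closed subscheme $Y$ of a projective variety over a number field, the height $h_Y(x)$ is a logarithmic gcd of the values at $x$ of the equations of $Y$. Silverman [Si] observed that, on an abelian variety and for $\operatorname{codim}Y\ge2$, Vojta's conjecture [Vo87, 3.4.3] predicts
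$$h_Y(x)\le\varepsilon h(x)+O(1)\tag{1}$$
for all rational points outside a proper closed subset. To my knowledge, the best previous results are the following.

* The analogue for tori is due to Bugeaud–Corvaja–Zannier [BCZ], Corvaja–Zannier [CZ05] and, in all dimensions, Levin [Le]. The proofs use the Subspace Theorem.
* Faltings [Fa, Theorem 2] bounded the contribution to (1) of any fixed finite set of places.
* McKinnon [McK] treated certain blow-ups of $E\times E$, for $E$ an elliptic curve of rank one.
* Yamanoi [Ya] proved the analogue for entire curves. In October 2026, G. Gao [Ga] proved the analogue over function fields of characteristic zero.

Over number fields, (1) has remained open even for the origin in a product of two elliptic curves. Its consequences are still stated conditionally in [CZ26, §3].

### New results

Write $N_{Y,S}$ for the sum of the local heights relative to $Y$ over the places outside $S$. Precise definitions are in §2.

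**Theorem 1.** *Let $G$ be a semiabelian variety over a number field $K$, and let $Y\subset G$ be a closed subscheme of codimension at least $2$. Let $\Gamma\subset G(\overline K)$ be a subgroup of finite rank, and let $S$ be a finite set of places such that $\Gamma$ is $S$-integral. For every $\varepsilon>0$ there are a constant $C$ and a finite union $Z$ of translates of proper semiabelian subvarieties of $G_{\overline K}$ such that*
$$N_{Y,S}(x)\le\varepsilon h(x)+C\qquad\text{for all }x\in\Gamma\setminus Z.$$
*If $G$ is abelian one may take $S=\emptyset$. In particular, (1) holds.*

**Corollary 2 (Vojta's main conjecture).** *Let $\mathcal V$ be a smooth projective variety over $K$ that is geometrically birational to an abelian variety. Let $\mathcal D$ be an effective divisor, $\mathcal A$ an ample divisor, $S$ a finite set of places and $\varepsilon>0$. Then, for $x\in\mathcal V(K)$ outside a proper closed subset,*
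$$m_S(\mathcal D,x)+h_{K_{\mathcal V}}(x)\le\varepsilon h_{\mathcal A}(x)+O(1).$$

For a rational point $P\ne O$ on an integral Weierstrass model over $\mathbb Q$, let $d(P)^2$ be the denominator of its $x$-coordinate, with $d(P)>0$.

**Corollary 3.** *Let $E_1,E_2$ be elliptic curves over $\mathbb Q$, and let $\varepsilon>0$. Below, $P\in E_1(\mathbb Q)$ and $Q\in E_2(\mathbb Q)$ are nonzero.*

*(a) Outside finitely many translates of proper abelian subvarieties of $E_1\times E_2$,*
$$\log\gcd(d(P),d(Q))\le\varepsilon\,(h(P)+h(Q)).$$
*In particular, if $\mathbb Z\cdot(P,Q)$ is Zariski dense, then $\log\gcd(d(nP),d(nQ))=o(n^2)$.*

*(b) For integers $u\ne1$ composed of primes from a fixed finite set,*
$$\log\gcd(d(P),u-1)\le\varepsilon\,(h(P)+\log|u|)+O(1).$$

*(c) If $d(P)=d(Q)$ for infinitely many pairs, then there is a $\mathbb Q$-isomorphism $\phi:E_1\to E_2$ such that $Q=\pm\phi(P)$ for all but finitely many of these pairs.*

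Parts (a) and (b) are the bounds obtained conditionally in [Si, §1]. For $E_1=E_2$, part (c) is stated conditionally in [CZ26, §3].

The results are ineffective, and $Z$ depends on $\Gamma$. I do not prove Vojta's supplementary prediction that the positive-dimensional part of the exceptional set is independent of the field.

### Method and credit

The organising idea has a parallel in Jossen [Jo]. He encodes a 1-motive $M$ as a single point of a semiabelian variety, and takes the smallest semiabelian subvariety $P(M)$ containing that point modulo torsion. He then proves that there is no further constraint: the unipotent part of the Galois image is as large as $P(M)$ allows.

We encode a whole sequence of counterexamples as a single point $x$ over a large field, and replace "torsion" by "of negligible height". Theorem 4 says that the resulting smallest subgroup $P(x)$ is again the only constraint on $x$. We prove this maximality by Diophantine approximation.

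Inside $P(x)$ we then use $m$ terms of the sequence at once. The main new point is a dimension count. In codimension two, one can impose vanishing conditions in all $m$ factors at a height cost of order $\sqrt m$, while the gain is of order $m$.

The approximation framework is that of Vojta and Faltings [Fa, Vo96]. This includes the line bundles, the multipliers in §4 and the homogeneity argument in Lemma 9. Theorem 4 is a moving-target form of Mordell–Lang, close to the generalised Vojta inequalities of Rémond, Ange and Dill (see [Di]); we prove it directly. Fields of sequences of small height appear in Vojta's work on moving targets and in the globally valued fields of Ben Yaacov and Hrushovski.

## 2. Heights and quoted results

We enlarge $K$ freely. Absolute values extend the usual ones on $\mathbb Q$. The symbol $\sum_v$ denotes the sum over the places of a sufficiently large number field $K'$, with weights $[K'_v:\mathbb Q_v]/[K':\mathbb Q]$. An *$M$-constant* is a family $\kappa_v\ge0$ that depends only on the place of $\mathbb Q$ below $v$ and vanishes for almost all such places. The height of a polynomial is the projective height of its coefficients.

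Write $1\to\mathbb G_m^r\to G\xrightarrow{\pi}A\to0$ and $g=\dim A$. Then $\pi_*\mathcal O_G=\bigoplus_{w\in\mathbb Z^r}Q_w$ with $Q_w\in\operatorname{Pic}^0(A)$. We use the same letter for a line bundle $M$ on $A$ and its pullback to $G$. Thus
$$H^0(G,M)=\bigoplus_w H^0(G,M)_w,\qquad H^0(G,M)_w=H^0(A,M\otimes Q_w).$$
We call $w$ the *weight*.

Rigidified line bundles on abelian varieties carry canonical metrics, compatible with tensor products and with pullback by homomorphisms [BG, §9.5]. Those on the $Q_w$ define homomorphisms $\lambda_v:G(\mathbb C_v)\to\mathbb R^r$, functorial in $G$, such that
$$\|f(y)\|_{M,v}=\|f(\pi y)\|_{M\otimes Q_w,v}\,e^{\langle w,\lambda_v(y)\rangle}$$
for $f$ of weight $w$ (compare [Vo96, §2]). For a torus, $\lambda_v(y)=(\log|y_j|_v)_j$. We use the maximum norm on weights and the $\ell^1$-norm on values of $\lambda_v$.

Let $L$ be the fourth power of a symmetric ample bundle on $A$. Fix bases $\mathcal B_w$ of $H^0(G,L)_w$. Since $L\otimes Q_w$ is globally generated, for each $w$ there is an $M$-constant with
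$$\Big|\log\max_{\theta\in\mathcal B_w}\|\theta(y)\|_v-\langle w,\lambda_v(y)\rangle\Big|\le\kappa_v.\tag{2}$$

By Mumford [Mu, Theorem 9], the multiplication
$$H^0(G,L^n)_w\otimes H^0(G,L)_{w'}\to H^0(G,L^{n+1})_{w+w'}$$
is surjective for $n\ge1$. Hence, for a positive integer $C$:

**(M)** If $|w|\le Cn$, then $H^0(G,L^n)_w$ is spanned by products of $n$ elements of $\bigcup_{|w'|\le C}\mathcal B_{w'}$.

Put $R_n=\bigoplus_{|w|\le n}H^0(G,L^n)_w$. The ring $R=\bigoplus R_n$ is generated by $R_1$. The projective variety $\overline G=\operatorname{Proj}R$ contains $G$ as the union of the affine open sets $\{\vartheta\ne0\}$, $\vartheta\in\mathcal B_0$. Define
$$|x|_{\rm ab}=\hat h_L(\pi x)^{1/2},\qquad |x|_{\rm tor}=\sum_v|\lambda_v(x)|,\qquad h(x)=|x|_{\rm ab}^2+|x|_{\rm tor}.$$
The first two functions extend to seminorms on $G(\overline{\mathbb Q})\otimes\mathbb R$. By (2), $h$ is the Weil height given by $R_1$, up to $O(1)$.

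A point $x$ is *$S$-integral* if $\lambda_v(x)=0$ for all $v$ not above $S$. Every group of finite rank is $S$-integral for some finite $S$. Choose equations $f_1,\dots,f_p\in R_{q_0}$ for $Y$ in $G$, and put
$$N_{Y,S}(x)=\sum_{v\notin S}\log^+\frac1{\max_j\|f_j(x)\|_v}\qquad(x\notin Y).$$
For abelian $G$ we have $N_{Y,\emptyset}=h_Y+O(1)$. In general, the product formula and (2) give
$$N_{Y,S}(x)\le q_0h(x)+O(1).\tag{3}$$

We use two standard tools.

**Siegel's lemma** (Bombieri–Vaaler; see [BG, §2.9]). Consider a homogeneous linear system in $N$ unknowns over a number field $K'$, whose solution space has dimension at least $N/2$. Suppose its coefficients have $v$-adic absolute values at most $e^{\eta_v}$, with $\eta_v\ge0$. Then it has a nonzero solution of projective height at most $\sum_v\eta_v+\log N+O_{K'}(1)$.

**Product theorem** (Faltings [Fa]; explicit form in [Ev]). Given $m\ge2$, $d\ge1$ and $\delta>0$, there is $C$ with the following property. Let $f\neq0$ be a polynomial over $\overline{\mathbb Q}$ in $m$ blocks of $d$ variables. Suppose it has degree at most $d_i$ in block $i$, where $d_i/d_{i+1}\ge C$. Suppose that all derivatives $\partial^\alpha f$ with $\sum_i|\alpha_i|/d_i\le\delta$ vanish at $(u_1,\dots,u_m)$. Then some $u_i$ is a zero of a nonzero polynomial of degree at most $C$ and height at most $C(h(f)+d_1)/d_i$.

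The usual statement places $u_i$ on a proper subvariety with such bounds. The Chow form of that subvariety supplies the polynomial.

## 3. The smallest subgroup attached to a sequence

Fix positive reals $H_n\to\infty$ and a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. Inside the ultrapower of $\overline{\mathbb Q}$, define
$$k=\{(a_n):\lim_{\mathcal U}h(a_n)/H_n=0\}\ \subset\ F=\{(a_n):\lim_{\mathcal U}h(a_n)/H_n<\infty\}.$$
The elementary height inequalities show that both are algebraically closed fields containing $\overline{\mathbb Q}$.

Any finite collection of varieties, sections and identities over $k$ is defined over a finitely generated $\overline{\mathbb Q}$-subalgebra. It therefore specialises at $\mathcal U$-almost every $n$, with coefficients of height $o(H_n)$. Constructible properties, such as geometric irreducibility, dimension and finiteness of a stabiliser, persist for almost all $n$.

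A point $x\in G(F)$ is represented by points $x_n$ with $h(x_n)=O(H_n)$. Its *locus* is the smallest closed $k$-subvariety $X\subset G_k$ with $x\in X(F)$. Thus $X$ is irreducible and $k(X)\subset F$.

Call $x$ *directed* if, along $\mathcal U$, the sequence $x_n/\sqrt{H_n}$ is Cauchy for $|\cdot|_{\rm ab}$ and $x_n/H_n$ is Cauchy for $|\cdot|_{\rm tor}$. If all $x_n$ lie in a group of finite rank, then $x$ is directed, by compactness in finite dimension.

Directedness is preserved by translation by $G(k)$ and by homomorphisms. It is also preserved on passing to a semiabelian subvariety containing $x$, since the seminorms of the subvariety are equivalent to the restricted ones. Recall that all semiabelian subvarieties of $G_k$ are defined over $\overline{\mathbb Q}$.

**Theorem 4.** *Let $x\in G(F)$ be directed. There is a smallest semiabelian subvariety $P(x)\subset G$ such that $x\in P(x)(F)+G(k)$. The locus of $x$ is a translate of $P(x)_k$.*

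We prove this in §5.

## 4. Auxiliary sections

### 4.1. Coordinates

Let $x$ be directed, with locus $X$ of dimension $d\ge1$. Let $\overline X$ be the closure of $X$ in $\overline G_k$. Choose $q\geq 1$ and $t_0,\dots,t_d\in R_q\otimes k$ without a common zero on $\overline X$. They define a finite surjection $\overline X\to\mathbb P^d$, say of degree $\mu$. Put $\tau_j=t_j/t_0$ and $\tau=(\tau_1,\dots,\tau_d)$.

Choose a basis $\omega_1,\dots,\omega_\mu$ of $k(X)/k(\tau)$ consisting of functions in $(R_{q\ell}\otimes k)/t_0^\ell$, for some $\ell$. Let $\omega_1^*,\dots,\omega_\mu^*$ be the dual basis for the trace. We write $X_n$ for the specialisation of $X$, and omit the index $n$ on specialised functions.

**Lemma 5.** *After passing to a subsequence inside any prescribed member of $\mathcal U$ and renumbering, the following hold, with ordinary limits as $n\to\infty$.*

*(a) We have $H_{n+1}/H_n\to\infty$ and $h(x_n)\le C_0H_n$ for a constant $C_0$. Both Cauchy conditions hold.*

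*(b) The variety $X_n$ is irreducible of dimension $d$. The $t_j$ define a finite map $\overline X_n\to\mathbb P^d$ of degree $\mu$, and $\tau$ is defined and étale at $x_n$. For $y\in X_n(\mathbb C_v)$,*
$$\Big|\log\max_j\|t_j(y)\|_v-q|\lambda_v(y)|\Big|\le\gamma_{n,v},\qquad\text{where }\sum_v\gamma_{n,v}=o(H_n).$$

*(c) There are radii $0<\rho_{n,v}\le1$, with $\sum_v\log(1/\rho_{n,v})=O(H_n)$, such that the local inverse of $\tau$ at $x_n$ is analytic on the open polydisc of radius $\rho_{n,v}$. Let $U_{n,v}\subset X_n(\mathbb C_v)$ be its image. On $U_{n,v}$, the functions $\lambda_v$, $\log\|t_0\|_v$, $\log|\tau_j|_v$ and $\log|\omega_j^*|_v$ differ from their values at $x_n$ by at most an $M$-constant independent of $n$.*

*(d) For each $e\ge1$ there is $\delta_e>0$ such that, for large $n$, every nonzero polynomial of degree at most $e$ vanishing at $\tau(x_n)$ has height at least $\delta_eH_n$.*

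*Proof.* It suffices to prove (b)–(d) along $\mathcal U$. There are countably many conditions, so a diagonal choice then gives the subsequence, including (a).

The geometric assertions in (b) follow by specialisation. The upper bound follows from (2). The lower bound follows from (2) and Nullstellensatz identities over $k$, which express a power of each coordinate of $\overline X$ in terms of the $t_j$.

If (d) failed for some $e$, we would obtain a nonzero polynomial over $k$ vanishing at $\tau(x)$. But $\tau(x)$ is a transcendence basis of $k(X)/k$.

For (c), choose $\vartheta_0\in\mathcal B_0$ that is nonzero on $X$. Let $\varphi$ run through the nonzero functions on $X$ among
$$\theta/\vartheta_0\quad(\theta\in\mathcal B_w,\ |w|\le1),\qquad t_j/\vartheta_0^q,\qquad\omega_j^*.$$
Specialise the minimal equation of $\varphi$ over $k(\tau)$, with denominators cleared. Substitute $\tau=\tau(x_n)+u$ and $\varphi=\varphi(x_n)(1+z)$. By separability, the result can be written
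$$z=\sum_{|\alpha|\ge1\text{ or }j\ge2}a_{\alpha j}u^\alpha z^j,$$
with a fixed finite set of exponents and with $h(a_{\alpha j})=O(H_n)$.

Let $E_v$ be the maximum of $1$ and all $|a_{\alpha j}|_v$, over all $\varphi$. If $v$ is archimedean, multiply $E_v$ by a large fixed constant. Substitute $u=E_v^{-2}u'$ and $z=E_v^{-1}z'$. The new coefficients have absolute value at most $|a_{\alpha j}|_v/E_v$.

At a finite place, the solution $z'(u')$ with $z'(0)=0$ therefore has integral coefficients, so $|z|_v<1$ for $|u'|_v<1$. At an infinite place, the contraction principle gives an analytic solution there with $|z|_v\le1/2$.

Take $\rho_{n,v}=E_v^{-2}$. The $\theta/\vartheta_0$ are affine coordinates on an open subset of $G$, so these series give the local inverse. Each $|\varphi|_v$ is constant on $U_{n,v}$, up to a factor $2$ at infinite places. Now (2) gives (c). ∎

### 4.2. The space of sections

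Fix integers $m\ge2$ and $b\ge1$, and a rational number $0<a\le b$. For each $n$ put
$$\xi_i=x_{n+i},\qquad\xi=(\xi_1,\dots,\xi_m),\qquad\mathbf X=\prod_{i=1}^mX_{n+i}.$$
Let $c_i$ be an integer nearest to $(H_{n+i}/H_{n+1})^{1/2}$, so that $c_1=1$. Let $D$ run through the multiples of a sufficiently divisible integer depending on $n$. Set
$$D_i=D/c_i^2,\qquad T=DH_{n+1}.$$

**Limit convention.** We first let $D\to\infty$ and then $n\to\infty$. Thus a quantity is $o(T)$ if $\limsup_n\limsup_D|\cdot|/T=0$, and similarly for $o(1)$. Constants in $O(\cdot)$ are independent of $n$ and $D$.

We have $D_iH_{n+i}=(1+o(1))T$. Anything that is $O(D)$, or independent of $D$, is $o(T)$. For fixed $n$, all data are defined over a number field independent of $D$.

The symbol $\eta_v$ denotes nonnegative errors with $\sum_v\eta_v=o(T)$. They may change from line to line, and they are uniform in the variable point $y$.

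On $G^m$, with coordinates $y_i$, put $z_1=y_1$ and $z_i=y_i-c_iy_1$ for $i\ge2$. This defines an automorphism of $G^m$, and likewise of $A^m$. Set
$$M=z_1^*L^{aD}\otimes\bigotimes_{i\ge2}z_i^*L^{bD_i},$$
$$\Delta=\Big\{w\in(\mathbb R^r)^m:\ \Big|\sum_iw_i/D_i\Big|\le a,\quad|w_i/D_i|\le b\ \ (i\ge2)\Big\},$$
$$V=\bigoplus_{w\in\Delta\cap\mathbb Z^{rm}}H^0(G^m,M)_w.$$
The bundle $M$ is ample on $A^m$, and $\log\dim V=O(\log D)$. On $\Delta$ we have $|w_i|\le mbD_i$ for all $i$. Put
$$\psi_v(y)=\max_{w\in\Delta}\sum_i\langle w_i,\lambda_v(y_i)\rangle=aD|\lambda_v(y_1)|+b\sum_{i\ge2}D_i\,|\lambda_v(y_i-c_i^2y_1)|.$$
By Lemma 5(a), both $|\xi_i-c_i\xi_1|_{\rm ab}^2$ and $|\xi_i-c_i^2\xi_1|_{\rm tor}$ are $o(H_{n+i})$. Therefore
$$\hat h_M(\xi)+\sum_v\psi_v(\xi)\le aC_0T+o(T).\tag{4}$$

In the coordinates $z$, the weight $w$ becomes $(\sum_ic_iw_i,w_2,\dots,w_m)$. For $w\in\Delta$, the first entry has norm at most $2mbD$. By (M), $V$ has a basis consisting of products of $O(D)$ sections $\theta(z_i)$, with $\theta$ in a fixed finite union of the sets $\mathcal B_{w'}$.

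Fix such a *monomial basis*. Let $|s|_v$ be the maximum absolute value of the coordinates of $s\in V$ in this basis. By (2),
$$\|s(y)\|_v\le|s|_v\,e^{\psi_v(y)+\eta_v}.\tag{5}$$

### 4.3. Passing to polynomials

Put $N_i=4mbD_i$. We have the isometry
$$(y_i+c_iy_1)^*L\otimes z_i^*L\simeq y_i^*L^2\otimes y_1^*L^{2c_i^2}.$$
It expresses $M^{-1}\otimes\bigotimes_iy_i^*L^{qN_i}$ as a product of nonnegative powers of the bundles $(y_i+c_iy_1)^*L$, $i\geq 2$, and $y_i^*L$. The total exponent is $O(D)$.

A *multiplier* $\sigma$ is a section of this product obtained by taking, in each factor, a power of an element of $\mathcal B_0$. By (2),
$$\big|\log\max_\sigma\|\sigma(y)\|_v\big|\le\eta_v.\tag{6}$$
For $s\in V$, define a rational function on $\mathbf X$ by
$$s^\sigma=s\sigma\Big/\prod_it_0(y_i)^{N_i}.$$
Write $\tau_{ij}=\tau_j(y_i)$ and $\omega_\beta=\prod_i\omega_{\beta_i}(y_i)$, and define $\omega^*_\beta$ similarly. Traces and norms refer to the extension $\overline{\mathbb Q}(\mathbf X)/\overline{\mathbb Q}(\tau_{ij})$, of degree $\mu^m$.

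**Lemma 6.** *The function $s^\sigma$ is integral over $\overline{\mathbb Q}[\tau_{ij}]$. Moreover:*

* *$\operatorname{Tr}(s^\sigma\omega_\beta)$ is a polynomial of degree at most $N_i+\ell$ in block $i$, with coefficients bounded by $|s|_ve^{\eta_v}$.*
* *$\operatorname{Nm}(s^\sigma)$ is a polynomial of degree at most $\mu^mN_i$ in block $i$, with coefficients bounded by $|s|_v^{\mu^m}e^{\eta_v}$.*

*Proof.* The numerator $s\sigma$ lies in $\bigotimes_iR_{qN_i}$. So $s^\sigma$, like $\omega_\beta$, is regular on $\prod_i(\overline X_{n+i}\setminus\{t_0=0\})$, which is finite over $\mathbb A^{md}$. This proves integrality, and shows that the traces and the norm are polynomials.

We have $\psi_v(y)\le\sum_iqN_i|\lambda_v(y_i)|$. Hence (5), (6) and Lemma 5(b) give
$$|s^\sigma(y)|_v\le|s|_ve^{\eta_v}\prod_i\max(1,|\tau(y_i)|_v)^{N_i}.$$
Similarly, $|\omega_\beta(y)|_v\le e^{\eta_v}\prod_i\max(1,|\tau(y_i)|_v)^\ell$.

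Sum or multiply over a general fibre. This bounds the trace and the norm on a dense open subset of affine space, and hence everywhere. Growth at an infinite place gives the degree bounds. The coefficients of a polynomial are bounded by its supremum on the unit polydisc, which gives the coefficient bounds. ∎

### 4.4. Leading derivatives

Trivialise $M$ near $\xi$, and expand $s|_{\mathbf X}$ in the local coordinates $\tau_{ij}-\tau_{ij}(\xi)$. Give a multi-index $\alpha=(\alpha_1,\dots,\alpha_m)$ the *order* $\sum_i|\alpha_i|/D_i$. Let $\operatorname{ind}(s)$ be the least order of a nonzero term, with $\operatorname{ind}(s)=\infty$ if $s|_{\mathbf X}=0$.

If $\alpha$ has order at most $\operatorname{ind}(s)$, its coefficient defines an element $\partial_\alpha s\in M|_\xi$, independent of the trivialisation.

When $d\ge2$, put
$$p_v(y)=\log\frac{\max_j\|t_j(y)\|_v}{\max(\|t_1(y)\|_v,\|t_2(y)\|_v)}\ \ge0,$$
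and consider the condition
$$\operatorname{Tr}(s^\sigma\omega_\beta)\in(\tau_{i1},\tau_{i2})^{D_i}\quad\text{for all }\sigma,\beta,i.\tag{7}$$

**Lemma 7.** *Let $s\in V$ depend on $n$ and $D$.*

*(a) If $s|_{\mathbf X}\ne0$ and $\sum_v\log|s|_v\le o(T)$, then $\operatorname{ind}(s)=o(1)$.*

*(b) If the order of $\alpha$ is $o(1)$ and at most $\operatorname{ind}(s)$, then*
$$\|\partial_\alpha s\|_v\le|s|_v\,e^{\psi_v(\xi)+\eta_v}.$$

*(c) If, in addition to the hypotheses of (b), condition (7) holds, then*
$$\|\partial_\alpha s\|_v\le|s|_v\exp\Big(\sum_iqN_i|\lambda_v(\xi_i)|-\sum_iD_ip_v(\xi_i)+\eta_v\Big).$$

*Proof.* (a) Choose $\sigma$ with $\sigma(\xi)\ne0$. The polynomial $f=\operatorname{Nm}(s^\sigma)$ is nonzero and has height $o(T)$ by Lemma 6. The characteristic equation of $s^\sigma$ shows that $s^\sigma$ divides $f$ in the local ring at $\xi$. So the index of $f$ is at least $\operatorname{ind}(s)$.

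Suppose $\operatorname{ind}(s)$ exceeds a fixed positive number for infinitely many $n$ and, for each of these, arbitrarily large $D$. Apply the product theorem with $d_i=\mu^mN_i$, noting that $D_i/D_{i+1}\to\infty$. Then some $\tau(x_{n+i})$ satisfies a nonzero polynomial of bounded degree and height $o(T)/D_i=o(H_{n+i})$. This contradicts Lemma 5(d).

(b) The $\alpha$-th Taylor coefficient of $s^\sigma$ is $(\partial_\alpha s)\sigma(\xi)/\prod_it_0(\xi_i)^{N_i}$. Apply Cauchy's inequality on $U_v=\prod_iU_{n+i,v}$. The total logarithmic loss from the radii is
$$\sum_v\sum_i|\alpha_i|\log(1/\rho_{n+i,v})=O\Big(\sum_i|\alpha_i|H_{n+i}\Big)=o(T).$$
At each place choose $\sigma$ with $\|\sigma(\xi)\|_v$ maximal. By (6),
$$\|\partial_\alpha s\|_v\le e^{\eta_v}\prod_i\|t_0(\xi_i)\|_v^{N_i}\ \max_\sigma\sup_{U_v}|s^\sigma|_v.\tag{8}$$
By Lemma 5(c), both $\psi_v$ and $\sum_iN_i\log\|t_0(y_i)\|_v$ vary on $U_v$ by at most $O(D)\kappa_v$. Now (5), (6) and (8) give (b).

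(c) Write $s^\sigma=\sum_\beta\operatorname{Tr}(s^\sigma\omega_\beta)\,\omega_\beta^*$. By (7) and Lemma 6, each monomial occurring in these traces has absolute value at $y$ at most
$$\prod_i\max(1,|\tau(y_i)|_v)^{N_i+\ell}\,e^{-D_ip_v(y_i)}.$$
The factors $\omega_\beta^*$ and the extra powers $\ell$ are independent of $D$, so on $U_v$ they are absorbed in $\eta_v$. So is the number of monomials at infinite places. Lemma 5(c) then gives
$$\sup_{U_v}|s^\sigma|_v\le|s|_ve^{\eta_v}\prod_i\max(1,|\tau(\xi_i)|_v)^{N_i}e^{-D_ip_v(\xi_i)}.$$
Insert this in (8). Since $\|t_0\|_v\max(1,|\tau|_v)=\max_j\|t_j\|_v$, Lemma 5(b) gives (c). ∎

## 5. Proof of Theorem 4

We first need a lower bound for the dimension of $V|_{\mathbf X}$.

Let $X\subset G$ be an irreducible closed subvariety over $\overline{\mathbb Q}$. A real valuation $\nu$ of $\overline{\mathbb Q}(X)$, trivial on constants, has a centre $W$ on $A$, which we regard as an irreducible closed subvariety. Trivialising the torus torsor $G\to A$ near the generic point of $W$ gives fibre coordinates $\chi_1,\dots,\chi_r$.

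The homomorphism $w\mapsto\nu(\chi^w)$ does not depend on the trivialisation. Let $\Lambda\subset\mathbb Z^r$ be its kernel. Call $\nu$ *full* if
$$\operatorname{rank}(\mathbb Z^r/\Lambda)+\dim W=\dim X.$$
The inequality $\le$ always holds, by Abhyankar's inequality. When $G$ is abelian, the trivial valuation suffices in the next lemma.

**Lemma 8.** *Full valuations exist. Suppose that $X$ has finite stabiliser.*

*(a) For each nonzero cocharacter $u$ of $\mathbb G_m^r$, some full valuation has $\Lambda\not\subset u^\perp$.*

*(b) For each nonzero abelian subvariety $B\subset A$, some full valuation has $W+B\ne W$.*

*Proof.* Let $Z$ be the closure of $\pi(X)$, let $K_Z$ be its function field, and put $e=\dim X-\dim Z$. Some monomials $\chi^{w_1},\dots,\chi^{w_e}$ form a transcendence basis of $\overline{\mathbb Q}(X)/K_Z$. Take the monomial valuation that is trivial on $K_Z$ and gives them $\mathbb Q$-linearly independent values. Any extension to $\overline{\mathbb Q}(X)$ is full, with $W=Z$.

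(a) Since $X$ is not stable under $u(\mathbb G_m)$, it is generically finite over its image in $G/u(\mathbb G_m)$. So we can choose all $w_j$ in $u^\perp$. Then $\Lambda+u^\perp$ has rank $r$, which proves (a).

(b) We may assume $Z+B=Z$. Reorder the coordinates so that $\chi_1,\dots,\chi_e$ is a transcendence basis over $K_Z$. For each $l>e$, let $\Phi_l=0$ be the irreducible Laurent relation over $K_Z$ between $\chi_1,\dots,\chi_e,\chi_l$ on $X$.

Write $\Phi_l=\sum_wf_{l,w}$ as a sum of nonzero terms of weight $w$. Each $f_{l,w}$ is a rational section of $Q_w|_Z$. After division by a vertex term, $0$ is a vertex of the Newton polytope and $f_{l,0}=1$.

*Case 1: some $f_{l,w}$ has a pole along a prime divisor $W\subset Z$ dominating $Z/B$.* Note that $Z$ is smooth at the generic point of $W$. Choose the coordinates $\chi_j$ from a trivialisation near that point.

The lower convex hull of the points $(w,\operatorname{ord}_Wf_{l,w})$ has the vertex $(0,0)$ and a vertex of negative height. It therefore has a non-horizontal edge. The dual cell of the tropical hypersurface has dimension $e$, and lies in an affine hyperplane of $\mathbb R^{e+1}$ not containing $0$. Hence it contains a point with $\mathbb Q$-linearly independent coordinates.

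By Kapranov's theorem [MS, §3.1], this point is the valuation of a zero of $\Phi_l$ over an algebraically closed extension of $(K_Z,\operatorname{ord}_W)$ with value group $\mathbb R$. By Abhyankar's inequality, the zero has transcendence degree at least $e$ over $K_Z$. It is therefore a generic zero.

Extend the resulting valuation to $\overline{\mathbb Q}(X)$. It has centre $W$ and $\operatorname{rank}(\mathbb Z^r/\Lambda)\ge e+1$, so it is full. Since $W$ dominates $Z/B$ and $W\ne Z$, it is not $B$-stable.

*Case 2: there is no such pole.* Then all $f_{l,w}$ are regular over a dense $B$-stable open set $Z^\circ\subset Z$. A section of an algebraically trivial bundle on a coset of $B$ is either zero or nowhere zero. By Rosenlicht's lemma, an invertible regular function on a connected algebraic group is a constant times a character. So on each coset of $\pi^{-1}(B)$ over $Z^\circ$, each $f_{l,w}$ is a constant times a translate of a character.

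Let $G_1$ be the identity component of the common kernel of all characters of $\pi^{-1}(B)$. It has positive dimension, because $\pi^{-1}(B)$ is not affine. All the $\Phi_l$ are $G_1$-invariant on $\pi^{-1}(Z^\circ)$.

Near the generic point of $X$, their common zero set is quasi-finite over $Z\times\mathbb G_m^e$. So $X$ is the closure of an irreducible component of this zero set. The connected group $G_1$ therefore stabilises $X$, a contradiction. ∎

**Lemma 9.** *In §4.2, take $m=\dim G+1$ and $b=1$. Suppose the $X_{n+i}$ have finite stabilisers. For every $0<a\le1$ and fixed $n$,*
$$\liminf_{D\to\infty}\ \frac{\dim(V|_{\mathbf X})}{\prod_iD_i^d}\ \ge\ \frac1{(md)!}.$$

*Proof.* We choose full valuations $\nu_i$ on the factors, with data $\Lambda_i,W_i$, and smooth points $u_i\in W_i(\mathbb C)$, such that
$$\sum_i\Lambda_i\otimes\mathbb R=\mathbb R^r,\qquad\bigcap_iT_{u_i}W_i=0\ \text{ in }\operatorname{Lie}A_{\mathbb C}.\tag{9}$$
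Lemma 8(a) achieves the first condition using at most $r$ factors.

For the second, suppose a nonzero invariant vector field is tangent to $W$ at every smooth point. Then $W$ is stable under the Zariski closure $B$ of the corresponding one-parameter subgroup. So Lemma 8(b) lets each further factor lower the dimension of the intersection, until it is zero. This uses at most $g$ factors.

Put $e_i=\operatorname{rank}(\mathbb Z^r/\Lambda_i)$, $e=\sum e_i$, $\mathbf W=\prod W_i$ and $f=\dim\mathbf W$. Thus $e+f=md$. Rescale the $\nu_i$ so that their value groups are in direct sum in $\mathbb R$.

Their tensor product defines a valuation $\nu$ of $\overline{\mathbb Q}(\mathbf X)$ with centre $\mathbf W$. Indeed, the tensor product of the associated graded domains over the algebraically closed field $\overline{\mathbb Q}$ is a domain.

Trivialise $M$ near the generic point of $\mathbf W$. A section in $H^0(A^m,M\otimes Q_w)$ with nonzero restriction to $\mathbf W$ has valuation $\sum_i\nu_i(\chi^{w_i})$. This value determines the class of $w$ in $\prod_i\mathbb Z^r/\Lambda_i\simeq\mathbb Z^e$. Elements with distinct valuations are linearly independent. Hence $\dim(V|_{\mathbf X})\ge I_1I_2$, where

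* $I_1$ is the number of classes represented in $\Delta\cap\mathbb Z^{rm}$;
* $I_2$ is the minimum over $w$ of the rank of the restriction of $H^0(A^m,M\otimes Q_w)$ to $\mathbf W$.

*The factor $I_1$.* The polytope $\Delta$ is $D$ times a fixed polytope with $0$ in its interior. A lattice point in the image of $(1-\epsilon)\Delta$ has an integral lift within bounded distance of $(1-\epsilon)\Delta$, hence in $\Delta$ for large $D$. So $I_1$ is asymptotic to the volume of the image of $\Delta$ in $\mathbb R^e$.

By (9), the lattice polytope $\{\sum_iw_i=0,\ |w_i|\le1\ (i\ge2)\}$ has full-dimensional image. That image has volume at least $1/e!$. The scaling $w_i\mapsto D_iw_i$ sends this polytope into $\Delta$. Therefore
$$I_1\ge(1+o(1))\prod_iD_i^{e_i}\big/e!.$$

*The factor $I_2$.* Serre vanishing, uniformly over $\operatorname{Pic}^0(A^m)$, gives $I_2=(1+o(1))(M^f\cdot\mathbf W)/f!$. Dropping the nef factor $z_1^*L^{aD}$ cannot increase the intersection number. The remaining bundle has invariant curvature form
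$$\sum_{i\ge2}\big\|\sqrt{D_i}\,\zeta_i-\sqrt{D_1}\,\zeta_1\big\|_L^2,\qquad\zeta_i\in\operatorname{Lie}A_{\mathbb C}.$$
Each tangent space of $\mathbf W$ at a smooth point is a product. So the top power of this form is $\prod_iD_i^{\dim W_i}$ times the top power obtained with all $D_i=1$. The integral of the latter is an integer, and it is positive by (9). Thus
$$I_2\ge(1+o(1))\prod_iD_i^{\dim W_i}\big/f!.$$

Finally, $e_i+\dim W_i=d$ and $e!\,f!\le(md)!$. ∎

*Proof of Theorem 4.* It suffices to show that the locus $X$ is a translate of a semiabelian subvariety. Indeed, for a semiabelian subvariety $G'$, the condition $x\in G'(F)+G(k)$ says exactly that $X$ lies in a translate of $G'_k$.

Divide $G$ by the identity component of the stabiliser of $X$. We may then assume that the stabiliser is finite, and must show that $d=\dim X$ is zero.

Suppose $d\ge1$. Use §4 with $q=b=1$ and $m=\dim G+1$, choosing the subsequence so that all $X_n$ have finite stabiliser. Put
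$$J=4\,(md)!\,\mu^m(4m+2)^{md},$$
and choose $a\le 1$ with $aC_0<\delta_1/J$. Take $D$ divisible by $J$.

Let $V'\subset V$ be spanned by a subset of the monomial basis that restricts to a basis of $V|_{\mathbf X}$. We seek $s_0,\dots,s_{J-1}\in V'$, not all zero, with
$$\sum_js_j\,\tau_{11}^{jD/J}=0\quad\text{on }\mathbf X.\tag{10}$$
For a fixed multiplier $\sigma$ that is nonzero on $\mathbf X$, this is equivalent to
$$\sum_j\tau_{11}^{jD/J}\operatorname{Tr}(s_j^\sigma\omega_\beta)=0\quad\text{for all }\beta.$$

For large $D$, Lemma 6 shows that these are at most $\mu^m(4m+2)^{md}\prod_iD_i^d$ linear equations, with coefficients bounded by $e^{\eta_v}$. By Lemma 9 there are at least twice as many unknowns. Siegel's lemma gives a solution with $\sum_v\log\max_j|s_j|_v\le o(T)$.

Choose $\alpha$ of least order among the nonzero Taylor coefficients of all the $s_j$. Its order is $o(1)$ by Lemma 7(a). Equation (10) gives
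$$\sum_j(\partial_\alpha s_j)\,\tau_1(\xi_1)^{jD/J}=0.$$
Thus $\tau_1(\xi_1)^{D/J}$ is a root of a nonzero polynomial of degree less than $J$. By Lemma 7(b) and (4), the height of this polynomial is
$$\hat h_M(\xi)+\sum_v\log\max_j\|\partial_\alpha s_j\|_v\le aC_0T+o(T).$$
The height of a root exceeds this by at most $\log J$. Hence $(D/J)\,h(\tau_1(\xi_1))\le aC_0T+o(T)$.

But Lemma 5(d) gives $h(\tau_1(\xi_1))\ge\delta_1H_{n+1}$. So $\delta_1/J\le aC_0$, a contradiction. ∎

## 6. The gain in codimension two

**Proposition 10.** *Let $d=\dim G\ge2$, and let $x\in G(F)$ be directed with locus $G_k$. Suppose that $\sum_{v\notin S}|\lambda_v(x_n)|=o(H_n)$ along $\mathcal U$. Let $t_0,\dots,t_d\in R_q\otimes k$ have no common zero on $\overline G_k$, and define $p_v$ as in §4.4. Then, along $\mathcal U$,*
$$\sum_{v\notin S}p_v(x_n)=o(H_n).$$

*Proof.* Suppose not. Choose the subsequence of Lemma 5 so that the hypothesis on $\lambda_v$ holds as an ordinary limit, and so that $\sum_{v\notin S}p_v(x_n)\ge\delta H_n$ for a fixed $\delta>0$. Take a perfect square $m\geq4$ so large that
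$$a=b=4qd\sqrt m\quad\text{satisfies}\quad bC_0<m\delta.$$
Here $\mathbf X=G^m$.

*Step 1: the conditions in one factor.* Fix $i$. Let $\Pi\subset[-q,q]^r$ be the convex hull of the weights occurring in $t_1(y_i)$ and $t_2(y_i)$, placed in the $i$-th factor of $(\mathbb R^r)^m$. For $j=0,1,2$, put
$$M_j=M\otimes y_i^*L^{-jqD_i},\qquad\Delta_j=\{w:w+jD_i\Pi\subset\Delta\},$$
$$V_j=\bigoplus_{w\in\Delta_j\cap\mathbb Z^{rm}}H^0(G^m,M_j)_w.$$
Thus $V_0=V$. Let $V^{(i)}$ be the image of the map
$$V_1^{\oplus2}\to V,\qquad(s_1,s_2)\mapsto t_1(y_i)^{D_i}s_1+t_2(y_i)^{D_i}s_2.$$

The sections $t_1,t_2$ have no common divisor on the smooth variety $G$. So each element of the kernel has the form $(t_2^{D_i}u,-t_1^{D_i}u)$ with $u\in H^0(G^m,M_2)$. Newton polytopes add under multiplication. Hence $\operatorname{Newt}(u)+D_i\Pi\subset\Delta_1$, and $u\in V_2$. It follows that
$$\operatorname{codim}V^{(i)}\le\dim V_0-2\dim V_1+\dim V_2.\tag{11}$$

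In the coordinates $z$, the class of $M_j$ relative to $L$ is given by the symmetric matrix
$$b\operatorname{diag}(D_1,\dots,D_m)-jqD_i\,\mathbf v\mathbf v^{\mathsf T}.$$
Here $\mathbf v=\mathbf e_1$ if $i=1$, and $\mathbf v=c_i\mathbf e_1+\mathbf e_i$ otherwise. Since $D_ic_i^2=D_1$, the determinant is $1-j\gamma$ times the determinant for $j=0$, where $\gamma=q/b$ or $2q/b$ respectively.

As $2\gamma<1$, the matrix is positive definite. Riemann–Roch on $A^m$ gives, for every $w$,
$$h^0(A^m,M_j\otimes Q_w)=(1-j\gamma)^g\,h^0(A^m,M).$$

In the coordinates $\sum_lw_l/D_l,\ w_2/D_2,\dots,w_m/D_m$, the polytope $\Delta$ is a box of side $2b$. The polytope $\Delta_j$ is a box in which at most $2r$ sides have been shortened. Each is shortened by $j$ times a coordinate width of $\Pi$, and these widths are at most $2q$.

Counting lattice points, we obtain, as $D\to\infty$,
$$\frac{\dim V_j}{\dim V}\to f(j)=\prod_l(1-j\gamma_l),\qquad\gamma_l\ge0,\quad\sum_l\gamma_l\le\frac{2qg+2qr}b=\frac1{2\sqrt m}.$$
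On $[0,2]$ we have $f''\le(\sum_l\gamma_l)^2$. So (11) gives
$$\limsup_{D\to\infty}\frac{\operatorname{codim}V^{(i)}}{\dim V}\le f(0)-2f(1)+f(2)\le\frac1{4m}.$$
Consequently $\bigcap_{i=1}^mV^{(i)}$ has dimension at least $\frac12\dim V$ for large $D$.

*Step 2: a small section.* Let $s=t_1(y_i)^{D_i}s_1+t_2(y_i)^{D_i}s_2\in V^{(i)}$. Then
$$s^\sigma=\tau_{i1}^{D_i}u_1+\tau_{i2}^{D_i}u_2,\qquad u_j=t_0(y_i)^{D_i}s_j\sigma\Big/\prod_lt_0(y_l)^{N_l}.$$
The weights of these numerators satisfy $|w_l|\le(mb+2q)D_l\le qN_l$. So, as in Lemma 6, each $\operatorname{Tr}(u_j\omega_\beta)$ is a polynomial. Every element of $\bigcap_iV^{(i)}$ therefore satisfies (7).

Condition (7) requires certain coefficients of the traces to vanish. By Lemma 6, it is a linear system on $V$ with coefficients bounded by $e^{\eta_v}$. By Step 1 and Siegel's lemma, it has a nonzero solution $s$ with $\sum_v\log|s|_v\le o(T)$.

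*Step 3: the product formula.* Choose $\alpha$ of order $\operatorname{ind}(s)$ with $\partial_\alpha s\ne0$. This order is $o(1)$ by Lemma 7(a). Apply Lemma 7(b) at $v\in S$ and Lemma 7(c) at $v\notin S$. By hypothesis,
$$\sum_{v\notin S}\sum_iqN_i|\lambda_v(\xi_i)|=o(T).$$
Using $\psi_v\ge0$ and (4), we get
$$\begin{aligned}0&=\hat h_M(\xi)+\sum_v\log\|\partial_\alpha s\|_v\\&\le\hat h_M(\xi)+\sum_{v\in S}\psi_v(\xi)-\sum_iD_i\sum_{v\notin S}p_v(\xi_i)+o(T)\\&\le(bC_0-m\delta)\,T+o(T).\end{aligned}$$
This contradicts the choice of $m$. ∎

## 7. Proof of Theorem 1

It suffices to prove the inequality outside some proper closed subset containing $Y$. Indeed, by the Mordell–Lang theorem [McQ], the points of $\Gamma$ in such a subset lie in finitely many translates of proper semiabelian subvarieties.

Suppose that no closed subset and constant work. Enumerate the proper closed subsets of $G_{\overline{\mathbb Q}}$. Choose $x_n\in\Gamma\setminus Y$, outside the first $n$ of them, with
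$$N_{Y,S}(x_n)>\varepsilon h(x_n)+n.\tag{12}$$
By (3), $H_n=h(x_n)$ tends to infinity. Form $k\subset F$ as in §3. All limits below are along $\mathcal U$. The point $x=(x_n)\in G(F)$ is directed, and lies in no proper subvariety defined over $\overline{\mathbb Q}$.

**Reduction to $P(x)$.** Put $G'=P(x)$. By Theorem 4 we can write $x=u+x'$, where $u\in G(k)$ and $x'\in G'(F)$ is directed with locus $G'_k$. We mark the objects of §2 for $G'$ with a prime. Since $x_n$ is $S$-integral,
$$\sum_{v\notin S}|\lambda'_v(x'_n)|=O(|u_n|_{\rm tor})=o(H_n).\tag{13}$$

Let $Y'=G'_k\cap(Y_k-u)$, as a scheme. The image of $u$ in $G/G'$ equals that of $x$, so it is generic over $\overline{\mathbb Q}$. Hence $Y'$ is isomorphic to a base change of the generic fibre of $Y\to G/G'$. It is therefore empty or of dimension at most $\dim G'-2$.

**Comparison of local heights.** Suppose $t\in R'_q\otimes k$ vanishes on the scheme $Y'$. We claim that, for $v\notin S$,
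$$\|t(x'_n)\|_v\le\exp\big(\gamma_{n,v}+C|\lambda'_v(x'_n)|\big)\max_j\|f_j(x_n)\|_v,\tag{14}$$
where $C$ is constant, $\gamma_{n,v}\ge0$ and $\sum_v\gamma_{n,v}=o(H_n)$.

For $\vartheta\in\mathcal B_0$ and $\vartheta'\in\mathcal B'_0$, consider the open set
$$\{y\in G'_k:\ \vartheta'(y)\ne0,\ \vartheta(y+u)\ne0\}.$$
It is affine. Its coordinate ring is generated by the functions $(\theta'/\vartheta')(y)$ and $(\theta/\vartheta)(y+u)$, where $\theta'$ and $\theta$ run through the bases of $R'_1$ and $R_1$. On this set,
$$t/\vartheta'^{\,q}=\sum_ja_j\cdot(f_j/\vartheta^{q_0})(y+u),$$
where the $a_j$ are polynomials over $k$ in these generators.

Specialise these finitely many identities. At each place choose $\vartheta$ and $\vartheta'$ of largest norm at $x_n$ and $x'_n$ respectively. Then (2) and $\lambda_v(x_n)=0$ give (14).

**Conclusion.** If $Y'$ is empty, take $t=1$. Then (13) and (14) give $N_{Y,S}(x_n)=o(H_n)$, contradicting (12).

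Otherwise $d=\dim G'\ge2$, and the closure of $Y'$ in $\overline{G'}_k$ has codimension at least $2$. For large $q$, choose $t_1,t_2\in R'_q\otimes k$ that vanish on the scheme $Y'$ and whose common zero set in $\overline{G'}_k$ has codimension $2$. Add general forms $t_0,t_3,\dots,t_d$, so that there is no common zero.

Apply (14) to $t_1$ and $t_2$, and use the lower bound for $\max_j\|t_j\|_v$ from Lemma 5(b), which holds along $\mathcal U$. Together with (13), this gives
$$N_{Y,S}(x_n)\le\sum_{v\notin S}p_v(x'_n)+o(H_n).$$
The right side is $o(H_n)$ by Proposition 10. This again contradicts (12). ∎

## 8. Proofs of the corollaries

*Proof of Corollary 2.* A rational map from a smooth variety to an abelian variety is a morphism. So, after enlarging $K$, there is a birational morphism $f:\mathcal V\to A$.

The canonical class of $\mathcal V$ is represented by the effective ramification divisor $\mathcal R$ of $f$. Its scheme-theoretic image $Y$ has codimension at least $2$. Since $\mathcal R\subset f^{-1}(Y)$ as schemes, outside $f^{-1}(Y)$ we have
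$$h_{K_{\mathcal V}}\le h_Y\circ f+O(1).$$
Theorem 1, with $\Gamma=A(K)$, bounds this by $\varepsilon'h\circ f+O(1)$ outside a proper closed subset, for any $\varepsilon'>0$.

Choose an effective divisor $\mathcal D'$ on $A$ with $\mathcal D\le f^*\mathcal D'$. Faltings' theorem [Fa, Theorem 2] gives $m_S(\mathcal D',\cdot)\le\varepsilon'h+O(1)$ on $A(K)\setminus\mathcal D'$. Finally, $h\circ f\le Ch_{\mathcal A}+O(1)$ for some $C$, so it suffices to take $\varepsilon'$ small. ∎

*Proof of Corollary 3.* (a) For $Y=\{(O,O)\}$ we have
$$\log\gcd(d(P),d(Q))\le h_Y(P,Q)+O(1).$$
Apply Theorem 1 with $\varepsilon/2$, and absorb the constant by adding finitely many points to $Z$. For the last assertion, note that a proper coset contains at most one multiple of a point generating a dense subgroup.

(b) Apply Theorem 1 to $G=E_1\times\mathbb G_m$, $Y=\{(O,1)\}$ and $\Gamma=E_1(\mathbb Q)\times\mathbb Z_S^\times$. Here $S$ consists of $\infty$ and the given primes. By Siegel's theorem, the primes in $S$ contribute at most $\varepsilon'h(P)+O(1)$ to $\log d(P)$, for any $\varepsilon'>0$. On each exceptional coset one of $P,u$ is constant, so the gcd is bounded there.

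(c) Siegel's theorem gives $\log d(P)\sim h_{(O)}(P)$, and likewise for $Q$. By (a), all but finitely many pairs with $d(P)=d(Q)$ lie on finitely many translates of elliptic curves.

Let $\mathcal C$ be such a translate containing infinitely many of the pairs. It is defined over $\mathbb Q$. Both projections $\mathrm{pr}_j:\mathcal C\to E_j$ are nonconstant, hence étale. Put $\mathcal D_j=\mathrm{pr}_j^*(O)$, and let $\mathcal D_0$ be the common part of $\mathcal D_1$ and $\mathcal D_2$. Along our pairs,
$$h_{\mathcal D_j}\sim\log\gcd(d(P),d(Q))\le h_{\mathcal D_0}+O(1).$$
Heights on a curve are asymptotically proportional to degrees. So $\deg\mathcal D_j\le\deg\mathcal D_0$, and therefore $\mathcal D_1=\mathcal D_2$.

Take a point of this divisor as origin of $\mathcal C$. The projections become isogenies with the same kernel. This kernel is trivial, because $\mathcal C$ is embedded in $E_1\times E_2$. So $\mathcal C$ is the graph of a $\mathbb Q$-isomorphism of elliptic curves, and such an isomorphism is unique up to sign. ∎
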